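# Logarithmic delocalization of tilted gradient Gibbs measures on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider integer-valued heights on $\mathbb Z^2$ with a finite convex nearest-neighbour gradient interaction. We prove that every tilt outside $\mathbb Z^2$ delocalizes the surface at least logarithmically, at every temperature: the variance of height differences, averaged over a box of side $r$, is at least $c_*\log r$ for large $r$. The constant $c_*$ does not depend on the potential, the temperature or the tilt. The result holds on the torus and in infinite volume, and covers the SOS and discrete Gaussian models at rational as well as irrational tilts. The main step is a quantitative non-coexistence theorem for planar clusters which needs no rotation or reflection symmetry.

## 1 Introduction

Integer-valued gradient fields are the standard effective models for crystal surfaces and lattice interfaces [Sh, Ve]. On any graph, the first question is whether their heights are localized. On regular trees, Henning and Külske [HK] constructed both localized and delocalized states. All of these have zero tilt, and they point to tilted states as a further challenge. Here we study the effect of a tilt on the square lattice, for the Hamiltonian

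$$\sum_{x\in\mathbb Z^2}\sum_{i=1,2}U_i\big(\varphi(x+e_i)-\varphi(x)\big)$$

with convex potentials $U_i$, which absorb the inverse temperature.

Without tilt, the SOS and discrete Gaussian models are localized at low temperature [BW] and have logarithmic variance at high temperature [FS]. Lammers [La] proved a dichotomy between these behaviours, with a universal lower bound on the coefficient of the logarithm. A non-integer tilt has long been expected to produce logarithmic fluctuations at every temperature; see [Ve] and the introduction of [LL1].

Sheffield [Sh] proved the qualitative statement that localized minimal phases in two dimensions have integer tilt. His argument gives no rate. Logarithmic rates are known in solvable or perturbative regimes:

- for dimers and weakly interacting dimers [KOS, GMT];
- for the potentials $\beta|j|^p$ with $p\le2$ at small $\beta$, by Ott and Schweiger [OS], following the qualitative result of [LO];
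- at large $\beta$ and for tilts with both coordinates nonzero, by Laslier and Lubetzky, who obtain the Gaussian free field limit for an SOS model with an added potential [LL1], and for the SOS model and Ising interfaces [LL2].

In higher dimensions tilted surfaces can be localized [AGP].

Our aim is the logarithmic lower bound without any small parameter.

### 1.1 Results

**Delocalization at every non-integer tilt.** Theorem 1 gives the bound $c_*\log r$ for all finite convex potentials and all $u\notin\mathbb Z^2$, with an absolute constant $c_*$. Corollary 1 deduces variance and anti-concentration bounds at most individual sites. We do not prove a matching upper bound or a scaling limit.

**The confined surface.** Theorem 1 follows from Theorem 2, which concerns a surface held near a tilted plane by a quadratic potential of strength $\lambda$. For small $\lambda$, each halving of $\lambda$ increases the mean square displacement by at least an absolute constant.

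**Ideas of proof.** Since $u\notin\mathbb Z^2$, a lattice translation changes the mean height by a fraction. Hence there are two independent confined surfaces whose difference $\psi$ has mean between $1/4$ and $3/4$. Suppose the mean square displacement hardly varies with $\lambda$. Cluster swapping then shows that this fractional mean is carried by clusters of both $\{\psi\ge1\}$ and $\{\psi\le0\}$ whose mass is much larger than $1/\lambda$. But averages of $\psi$ are already concentrated on volumes of order $1/\lambda$. Proposition 1 shows that these facts are incompatible in the plane.

Cluster swapping, and its combination with planar non-coexistence, are due to Sheffield [Sh]; see also [DRT]. The use of a fractional density resembles [AGL]. Locating crossings by quantiles is inspired by [Ta], and the covariance comparison in Lemma 4 goes back to [Ne]. The general crossing estimates of [KT] require symmetries which a tilt destroys. We work with volumes instead, and select the relevant shapes by an extremal argument.

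Section 2 states the main results and Section 3 the non-coexistence theorem. Section 4 gives applications. All proofs are in Section 5.

## 2 Delocalization of tilted gradient Gibbs measures

### 2.1 Definitions

Let $U_1,U_2:\mathbb Z\to[0,\infty)$ be convex, with $U_i(j)\to\infty$ as $|j|\to\infty$. Write $\nabla_i\varphi(x)=\varphi(x+e_i)-\varphi(x)$ and $\Lambda_r=\{0,\dots,r-1\}^2$.

An *invariant gradient measure* $\rho$ is a law of $\varphi:\mathbb Z^2\to\mathbb Z$ with $\varphi(0)=0$ under which $\nabla\varphi$ is translation invariant. Its *tilt* is $E\nabla\varphi(0)$. With $\operatorname{Ent}$ denoting Shannon entropy, put

$$\Phi_r(\rho)=\sum_iE\,U_i(\nabla_i\varphi(0))-r^{-2}\operatorname{Ent}(\nabla\varphi|_{\Lambda_r}),\qquad \Delta_r(\rho)=r^{-4}\sum_{x,y\in\Lambda_r}\operatorname{Var}(\varphi(x)-\varphi(y)),$$

where $\Phi_r=\infty$ if the energy is infinite. The specific free energy is $\Phi=\lim_r\Phi_r=\sup_r\Phi_r$.

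We call $\rho$ *minimal* if it minimizes $\Phi$ among measures of its tilt. By [Sh], minimal measures exist for every tilt and are gradient Gibbs measures. If $U_1=U_2$ is even, every ergodic gradient Gibbs measure of finite specific free energy is minimal [Sh]. Our proofs use only the definition of minimality.

For $v\in N^{-1}\mathbb Z^2$, let $\Omega_{N,v}$ be the set of $\varphi$ with $\varphi(x+Ne_i)=\varphi(x)+Nv_i$. Let $H_N$ be the Hamiltonian summed over $x\in\Lambda_N$. The *torus measure* $\mu_{N,v}$ has weights $e^{-H_N}$ on $\{\varphi\in\Omega_{N,v}:\varphi(0)=0\}$.

Throughout, $u\in\mathbb R^2\setminus\mathbb Z^2$ is fixed. Constants $c,C$ are absolute, while $C'$ may depend on $U=(U_1,U_2)$ and $u$.

### 2.2 The main result

**Theorem 1.** *There is an absolute constant $c_*>0$ with the following property. For all $U$ and $u\notin\mathbb Z^2$ there is $r_0$ such that, for $r\ge r_0$,*

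$$\Delta_r(\mu)\ge c_*\log r$$

*in each of the following cases:*

1. *$\mu$ is a minimal gradient Gibbs measure of tilt $u$;*
2. *$\mu=\mu_{N,v}$ with $N\ge r$ and $|v-u|_\infty\le1/N$.*

### 2.3 Setup for the confined surface

Let $M$ run through the common multiples of the denominators of the rational coordinates of $u$ (through all positive integers if there are none). Put $v_i=\lfloor Mu_i\rfloor/M$. For $\lambda\in(0,1]$ and $h\in\mathbb R$, let $\nu_{\lambda,h}$ be the measure on $\Omega_{M,v}$ with weights $e^{-H^\lambda}$, where

$$H^\lambda(\varphi)=H_M(\varphi)+\lambda\sum_{x\in\Lambda_M}(\varphi(x)-v\cdot x-h)^2 .$$

Its partition function is $Z_{M,v}(\lambda,h)$. Define

$$\mathcal V(\lambda)=\int_0^1M^{-2}\sum_{x\in\Lambda_M}E_{\nu_{\lambda,h}}(\varphi(x)-v\cdot x-h)^2\,dh .$$

**Theorem 2.** *There are an absolute constant $c_0>0$ and $\lambda_0=\lambda_0(U,u)>0$ such that $-\lambda\mathcal V'(\lambda)\ge c_0$ whenever $\lambda\le\lambda_0$ and $M\ge\lambda^{-2}$. In particular $\mathcal V(\lambda)\ge c_0\log(\lambda_0/\lambda)$.*

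By convexity, $\nu_{\lambda,h}$ satisfies the FKG lattice condition. It is therefore positively associated and stochastically increasing in $h$. Moreover,

$$\varphi\sim\nu_{\lambda,h}\quad\Longrightarrow\quad\varphi+1\sim\nu_{\lambda,h+1},\qquad\varphi(\cdot+w)\sim\nu_{\lambda,h+v\cdot w}.\tag{1}$$

**Lemma 1.** *Let $M\ge\lambda^{-2}$.*

1. *Under $\nu_{\lambda,h}$ we have $EH^\lambda\le C'M^2$. Under the torus measures of Theorem 1 we have $EH_N\le C'N^2$.*
2. *Under either measure, $\varphi(x)$ has a log-concave law.*
3. *For each $b\ge1$ there is $\kappa=\kappa(b,U,u)>0$ such that, if $M\ge10b$, two independent samples of $\nu_{\lambda,h}$ satisfy $\varphi>\varphi'$ throughout some fixed box of radius $b$ with probability at least $\kappa$. If $\mathcal V(\lambda)$ is large enough in terms of $b,U,u$, one can take $\kappa=1/6$.*

### 2.4 Background on cluster swapping

The following construction is a version of the one in [Sh]. Let $\varphi\sim\nu_{\lambda,h}$ and $\varphi'\sim\nu_{\lambda,h-\theta}$ be independent, with $0<\theta<1$. Then $\psi=\varphi-\varphi'$ is a function on the torus.

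Fix a level $l\in\{0,1\}$ and condition on the unordered pairs $\{\varphi(x),\varphi'(x)+l\}$. Let $J_x$ be the half-open integer interval from the smaller member to the larger. The nonzero signs of $\psi-l$ form an Ising model. Opposite signs at $x$ and $y=x+e_i$ cost the energy

$$D^l_{xy}=\sum_{a\in J_x}\sum_{b\in J_y}\big(U_i(b-a+1)+U_i(b-a-1)-2U_i(b-a)\big)\ge0,$$

and the confinement contributes the weight $\exp\big(\lambda(\theta-l)\sum_x(\psi_x-l)\big)$.

Take independent standard exponential variables $\xi^l_{xy}$. Call an edge *$l$-open* if its endpoints have the same nonzero sign and $\xi^l_{xy}<D^l_{xy}$. The resulting clusters $\mathcal C$ of $\{\psi\neq l\}$ have *weight* $\|\mathcal C\|=\sum_{x\in\mathcal C}|\psi_x-l|$. By the Edwards–Sokal coupling, given the pairs and the open edges,

$$\text{the cluster signs are independent, with means }\tanh\big(\lambda(\theta-l)\|\mathcal C\|\big).\tag{2}$$

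Let $G^+$ be the union of the positive $0$-clusters of weight at least $1/\lambda$. Let $G^-$ be the union of the negative $1$-clusters of weight at least $1/\lambda$. Thus $G^+\subset\{\psi\ge1\}$ and $G^-\subset\{\psi\le0\}$.

We lift $\omega=(\psi,G^+,G^-)$ periodically to $\mathbb Z^2$. We say that $\omega$ increases when $\psi$ and $G^+$ increase and $G^-$ decreases. Since $D^l_{xy}$ increases with $J_x$ and $J_y$, the triple $\omega$ is an increasing function of $(\varphi,-\varphi',-\xi^0,\xi^1)$. Hence it is positively associated.

## 3 Non-coexistence of large clusters

### 3.1 Five ordered laws

Put $g_z=(1-\psi_z)1_{z\in G^-}$. The *mass* of a set is the sum of $g$ over it. We write $\langle\cdot\rangle$ for the average of a periodic function of $z\in\mathbb Z^2$.

**Lemma 2.** *There is $q=q(u)$ such that the following holds for small $\lambda$ and $M\ge\lambda^{-2}$. Put*

$$\varepsilon=-\lambda\mathcal V'(\lambda),\qquad k_0=100q,\qquad R=200k_0,\qquad B=[-R,R]^2 .$$

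*There are symmetric $M$-periodic sets $\mathcal B_1,\mathcal B_2\subset\mathbb Z$, each containing $0$ and one of any $q$ consecutive integers. There are also laws $P_{-2},\dots,P_2$ of $\omega$ and periodic numbers $\epsilon_z\ge0$ with $\langle\epsilon_z\rangle\le C\varepsilon$, such that for each $j$:*

**(P1)** *$P_j$ is positively associated. If $j<2$, $T$ is increasing and $w\in\mathcal B=\mathcal B_1\times\mathcal B_2$, then $P_{j+1}(T+w)\ge P_j(T)$.*

**(P2)** *$0\le E_j\psi_z\le1$, $\ \frac14\le\langle E_j\psi_z\rangle\le\frac34$, and $\operatorname{Var}_j\sum_{z\in\Lambda_M}\psi_z\le CM^2/\lambda$.*

**(P3)** *For decreasing events $A$, increasing events $T$ and $V>0$:*

- *(a) $E_j[g_z;A]\le E_j[1-\psi_z;A]+\epsilon_z$;*
- *(b) $E_j[1-\psi_z;T]\le E_j[g_z;T]+\epsilon_z$;*
- *(c) $E_j[g_z;A]\le P_j(A)+2\epsilon_z$ if $A$ depends only on $G^+$;*
- *(d) $E_j[g_z;\text{ the component of }z\text{ in }G^-\text{ has mass}<V]\le\cosh^2(\lambda V)\,\epsilon_z$.*

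**(P4)** *On each translate of $B$, the events $\{\psi\ge1\text{ throughout}\}$ and $\{\psi\le0\text{ throughout}\}$ have probability at least $\kappa$, the constant of Lemma 1(3) for $b=R+q$.*

*These properties also hold after the mirror operation $(\psi,G^+,G^-,P_j)\mapsto(1-\psi,G^-,G^+,P_{-j})$.*

Property (P1) replaces translation invariance. Property (P3c) lets us treat the unbounded weights $g_z$ as if they were bounded.

**Proposition 1.** *For each $\kappa\in(0,1/6]$ there is $\varepsilon_0(\kappa)>0$ such that (P1)–(P4) and their mirror images imply $\varepsilon\ge\varepsilon_0(\kappa)$, provided $\lambda$ is small in terms of $\kappa,q$ and $M\ge\lambda^{-2}$.*

The rest of this section prepares a proof by contradiction. Given $\kappa$, we choose in order a small $\eta$, a much smaller $\eta'$, a large $K$, and finally $\varepsilon_0$. We assume $\varepsilon<\varepsilon_0$ and set

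$$W=K/\lambda .$$

A probability is *substantial* if it is bounded below in terms of $\kappa,\eta,\eta'$ only. We write $o(1)$ for quantities which vanish when first $\varepsilon_0\to0$ and then $K\to\infty$.

A set is *heavy* if its mass is at least $K^2W$. By (P2) and (P3),

$$\langle E_jg_z\rangle\le2,\qquad\langle E_j[g_z;\text{ the component of }z\text{ in }G^-\text{ is heavy}]\rangle\ge\tfrac14-o(1).\tag{3}$$

Definitions and lemmas below are stated for the sign $-$. Their mirror images define and give the corresponding statements for the sign $+$.

### 3.2 Cells and traps

All auxiliary constructions will be periodic, with a period that is a multiple of $M$. A *cell system* is a deterministic periodic family of sets $S_c\subset\mathbb Z^2$ such that:

- each $S_c$ has at most $CW$ sites, which are distinct modulo $M$;
- each site lies in at most $C$ of the sets;
- the number of cells per site of $\mathbb Z^2$ is at most $C/W$.

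**Lemma 3.** *Mark a random periodic set of cells, whose expected number per site is at most $\beta/W$. Then*

$$\langle E_j[g_z;\ z\in S_c\text{ for some marked }c]\rangle\le C\sqrt\beta+o(1).$$

A *trap* for $G^-$ consists of a cell system, increasing events $T_c$ of substantial $P_2$-probability, and decreasing events $A_z$ with $\langle E_2[g_z;A_z]\rangle\le1/10$, subject to the following condition. Put $T_z=\bigcap_{c:z\in S_c}T_c$. For each heavy component $F$ of $G^-$, the set

$$\{z\in F:\ T_z\text{ holds and }A_z\text{ fails}\}\tag{4}$$

must be covered by $C$ cells or have mass at most $KW$.

**Lemma 4.** *There is no trap.*

### 3.3 Walls and pillars

Paths are nearest-neighbour walks. Row $s$ is $\{x:x_2=s\}$. The *span* of a set is the difference between its highest and lowest rows.

For $n\ge1$, an *$(s,n)$-crossing* is a path joining rows $s$ and $s+n$, in either direction, whose other sites lie strictly between them. Its *foot* is the first coordinate of its endpoint in row $s$. Let $\Sigma(s,n,t)$ be the strip consisting of rows $s-t,\dots,s+n+t$.

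**Lemma 5.** *Let $\gamma$ be a path from row $r$ to row $r'>r$. Let $F$ be a connected set, disjoint from $\gamma$ and strictly between these rows. For an $(s,n)$-crossing $\Gamma\subset F$, count the subpaths of $\gamma$ which are $(s,n)$-crossings with foot to the left of the foot of $\Gamma$. The parity of this number depends on neither $s$ nor $\Gamma$.*

Put $X^-=\mathbb Z^2\setminus G^+\supset G^-$ and $X^+=\mathbb Z^2\setminus G^-\supset G^+$.

An *$(s,n,t)$-wall over $(a,b)$* is a connected subset of $\Sigma(s,n,t)$ which contains $(s,n)$-crossings with feet $\le a$ and $\ge b$. A path from below $\Sigma(s,n,t)$ to above it contains an odd number of $(s,n)$-crossings. Thus Lemma 5 gives:

$$\text{if all their feet lie in }(a,b),\text{ the path meets every }(s,n,t)\text{-wall over }(a,b).\tag{5}$$

A *scale* is a pair $(n,k)$ with $n\ge1$ and $k\in\{k_0,2k_0,4k_0,\dots\}$. We always write $L=W/k$.

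A *pillar at $s$* is an upward $(s-50k,\,n+100k)$-crossing in which no site is $n$ rows below an earlier site. For $|s'-s|\le50k$ it contains exactly one $(s',n)$-crossing, and so has a well-defined foot at $s'$. The sign $-$ *has pillars* at the scale $(n,k)$ if, for some $s$ and some interval of length $3L$, there is with substantial $P_{-1}$-probability a pillar at $s$ in $X^-$ whose foot at $s$ lies in that interval.

### 3.4 Regular scales

We use three objects attached to the box $B$.

- $\mathrm{Up}(s,n)$ is the event that a path in $X^-$ from $B$ stays in rows $\ge s$ and reaches a row $\ge s+n$.
- $\mathrm{Down}(s,n)$ is the event that a path in $X^-$ from $B$ stays in rows $\le s+n$ and reaches a row $\le s$.
- $\mathrm{Feet}(s,n,t)$ is the set of feet of the $(s,n)$-crossings in those components of $X^-\cap\Sigma(s,n,t)$ which meet $B$.

The event $\mathrm{Up}$ decreases with $s$, and $\mathrm{Down}$ increases with $s$. Consider the following conditions.

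- $\mathsf V(n,k)$: for some $s_0$, both $\mathrm{Down}(s_0,n)$ and $\mathrm{Up}(s_0+500k,n)$ have $P_{-1}$-probability at most $\eta$.
- $\mathsf H(n,t,L')$: for every $s$ there is an interval $I_s$ of length $L'$ with $P_{-1}(\mathrm{Feet}(s,n,t)\not\subset I_s)\le\eta'$.
- $\mathsf S(n)$: $\langle E_2[g_z;\mathrm{Short}_z(n)]\rangle\le1/50$. Here $\mathrm{Short}_z(n)$ is the decreasing event that $z$ lies in a heavy connected subset of $G^-$ of span at most $n$.
- $\mathsf T(m)$: for some $z$, the component of $z$ in $X^-$ has span at least $m$ with $P_2$-probability at least $\kappa$.

A scale $(n,k)$ is *regular* if $\mathsf V(n,k)$, $\mathsf H(n,4k,L)$, $\mathsf S(n)$ and $\mathsf T(n+2k)$ hold for both signs. Informally, the crossings attached to a given site then lie in a predictable region of height of order $k$ and width of order $L$.

**Lemma 6.**

1. *If $\mathsf H(n,t,L')$ fails, then for some $s$ and some interval of length $L'$, the set $X^-$ contains an $(s,n,t)$-wall over that interval with substantial $P_{-1}$-probability.*
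2. *Assume $\mathsf H(n,4k,L)$. If $\mathrm{Up}(s^+,n)$ and $\mathrm{Down}(s^-,n)$ have $P_{-1}$-probability at least $\eta$, where $s^+-s^-\ge200k$, then the sign $-$ has pillars.*
3. *At a regular scale, $L\ge R$. If moreover $k=k_0$, the sign $-$ has pillars.*

**Lemma 7.** *Let $(n,k)$ be regular and assume $\mathsf H(n,t,L')$, with $t\le20k$ and $L'\le L$. Let $\mathcal R\subset\mathbb Z$ be periodic with gaps in $[k,2k]$. Partition $\mathbb Z$ into intervals $I$ of $\ell=\lfloor L/1000\rfloor$ sites. There are a cell system indexed by the pairs $c=(s,I)$ with $s\in\mathcal R$, and decreasing events "$z$ is stray", such that*

$$\langle E_j[g_z;z\text{ is stray}]\rangle\le3\eta+o(1)\qquad(j\ge0)$$

*and the following holds. Suppose a connected set $F\subset X^-\cap\Sigma(s,n,t)$ contains a non-stray site $z$ and an $(s,n)$-crossing with foot in $I$. Then:*

1. *$|z_2-(s-s_0)|\le600k$, where $s_0$ is as in $\mathsf V(n,k)$;*
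2. *if $s\in\mathcal R$, then $z\in S_{(s,I)}$, and every $(s,n)$-crossing in $F$ has its foot within $L'$ of $I$.*

**Lemma 8.** *Let $(n,k)$ be regular.*

1. *There are decreasing events $A^0_z$ with $\langle E_2[g_z;A^0_z]\rangle\le1/25$ such that, in every heavy component of $G^-$ of span at most $n+4k$, the sites where $A_z^0$ fails have total mass at most $KW$.*
2. *$\mathsf T(n+4k)$ holds.*
3. *If $\mathsf S(n+1)$ fails, the sign $-$ has pillars at $(n,k)$.*

## 4 Applications

### 4.1 Delocalization at individual sites

In [HK], delocalization is expressed by the vanishing of the point probabilities of distant height differences. Here we obtain a rate.

**Corollary 1.** *Let $\delta\in(0,1)$, $N\ge r\ge r_1(U,u,\delta)$ and $|v-u|_\infty\le1/N$. Under $\mu_{N,v}$, all but a fraction $\delta$ of the sites $x\in\Lambda_r$ satisfy*

$$\operatorname{Var}\varphi(x)\ge c\,\delta^2\log r,\qquad\max_j\mu_{N,v}(\varphi(x)=j)\le\frac{C}{\delta\sqrt{\log r}}.$$

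### 4.2 Examples: SOS and discrete Gaussian models

The results apply to $U_i(j)=\beta_i|j|^p$ for all $p\ge1$ and $\beta_1,\beta_2>0$. This includes intermediate temperatures, axis-parallel tilts $(u_1,0)$, and rational tilts such as $(1/2,1/3)$. Only the threshold $r_0$ in Theorem 1 depends on these parameters.

The assumption $u\notin\mathbb Z^2$ cannot be dropped. For $p=2$, every integer tilt is equivalent to zero tilt, where the surface is localized at low temperature [BW].

## 5 Proofs

We use two standard facts. An integer-valued random variable satisfies

$$\operatorname{Ent}(Y)\le Ef(Y)+\log\sum_je^{-f(j)}.\tag{6}$$

A log-concave law on $\mathbb Z$ has all point probabilities at most $C/\sqrt{\operatorname{Var}}$ [BMM].

**Proof of Lemma 1.** (1) Apply (6) with $f=U_i/2$ to the gradients on a spanning tree, and with $f(j)=\lambda(j-h)^2/2$ to $\varphi(0)$. This gives $\operatorname{Ent}(\varphi)\le\frac12EH^\lambda+C'M^2$. Comparison with the configuration $\lfloor v\cdot x+h\rfloor$ gives $EH^\lambda-\operatorname{Ent}(\varphi)=-\log Z\le C'M^2$. The claim follows. The torus measure is treated in the same way.

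(2) In both cases convexity gives, for the weight $\pi$ of a configuration,

$$\pi(\varphi)\,\pi(\chi+1)\le\pi(\varphi\vee\chi)\,\pi((\varphi\wedge\chi)+1).$$

Apply the four functions theorem [AD] to the sets $\{\varphi(x)=j\}$ and $\{\chi(x)=j+1\}$.

(3) By (1) and Markov's inequality, there is a box of radius $b+1$ on which, with probability at least $7/8$, all terms of $H^\lambda$ are bounded in terms of $b,U,u$ for both samples. On this event the oscillation of $\psi=\varphi-\varphi'$ on the box is at most an integer $a=a(b,U,u)$.

At the centre, $\psi\ge0$ with probability at least $1/2$. On the intersection of these two events, add $a+1$ to $\varphi$ on the concentric box of radius $b$. This map is injective, changes weights by a bounded factor, and makes $\psi\ge1$ on that box. The first assertion follows.

For the second, let $Y$ have the law of $\varphi(0)$ under $\nu_{\lambda,0}$. This law is symmetric, by the symmetry $\varphi(x)\mapsto-\varphi(-x)$. By (1) and monotonicity in $h$, each variable $\varphi(x)-v\cdot x-h$ can be coupled within distance $1$ of $Y$. So every $\varphi(x)$ has standard deviation at least $\sqrt{\mathcal V(\lambda)}-2$.

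If this is large, log-concavity and the symmetry of $\psi$ show that $\psi>a$ at the centre with probability at least $3/8$. Then $\psi\ge1$ on the box with probability at least $1/4$. ∎

**Proof of Lemma 2.** Let $\mathcal B_i=\{t:\operatorname{dist}(v_it,\mathbb Z)\le1/2000\}$. If $u_i$ is rational, this set contains all multiples of its denominator. If $u_i$ is irrational, finitely many consecutive multiples of $u_i$ are $10^{-4}$-dense modulo $1$. In both cases the gaps are bounded by some $q(u)$ for all large $M$.

*Choice of the laws.* Under $\nu_{\lambda,h}$ put

$$m(h)=M^{-2}E\sum_x(\varphi(x)-v\cdot x),\qquad J(h)=\lambda M^{-2}\operatorname{Var}\sum_x(\varphi(x)-v\cdot x-h)^2 .$$

Then $m'(h)=2\lambda M^{-2}\operatorname{Var}\sum_x\varphi(x)$ and $\int_0^1J=\varepsilon$. By (1), $m(h+t)=m(h)+t$ and $J(h+t)=J(h)$ for every $t$ in the group $\mathbb Z+v\cdot\mathbb Z^2$. Since $v\notin\mathbb Z^2$, this group contains some $\theta\in[1/3,2/3]$.

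Choose an interval of length $1/100$ on which $m$ increases by at most $1/100$. Divide it into ten equal parts. By Markov's inequality we can choose $t_{-2}<\dots<t_2$ in alternate parts with $m'(t_j)\le30$ and $J(t_j)\le3000\varepsilon$.

Let $P_j$ be the law of $\omega$ for $\varphi\sim\nu_{\lambda,t_j}$ and $\varphi'\sim\nu_{\lambda,t_{-j}-\theta}$. Both the parameter difference $\theta_j=\theta+t_j-t_{-j}$ and the mean $\langle E_j\psi_z\rangle$ lie in $[1/4,3/4]$. The variance bound in (P2) follows from the bound on $m'$. The bounds on $E_j\psi_z$ follow from (2).

*Properties (P1) and (P4).* A translation in $\mathcal B$ shifts both parameters by a common integer, which does not affect $\omega$, and by a further amount of at most $10^{-3}\le t_{j+1}-t_j$. This gives (P1).

For the same reason, $\psi$ under $P_j$ dominates every $\mathcal B$-translate of the difference of two samples with the common parameter $t_j-\theta_j/2$. Every box of radius $R$ has a $\mathcal B$-translate inside the box of Lemma 1(3). This proves (P4) for $\psi\ge1$. For $\psi\le0$, use $1-\psi=(\varphi'+1)-\varphi$.

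*Property (P3).* Let $\mathcal C^l_z$ be the $l$-cluster of $z$, and set

$$\epsilon_z=2\sum_{j,l}E_j\Big[|\psi_z-l|\;\lambda\|\mathcal C_z^l\|\;\cosh^{-2}\big(\lambda(\theta_j-l)\|\mathcal C_z^l\|\big)\Big].$$

Consider the total square displacement of the two samples. By (2), its conditional variance given the level-$l$ pairs and open edges is

$$(\theta_j-l)^2\sum_{\mathcal C}\|\mathcal C\|^2\cosh^{-2}\big(\lambda(\theta_j-l)\|\mathcal C\|\big).$$

Its full variance is at most $C\varepsilon M^2/\lambda$. Since $|\theta_j-l|\ge1/4$, we get $\langle\epsilon_z\rangle\le C\varepsilon$.

For (a) and (b), condition on $\xi^0$, on the level-$1$ pairs and open edges, and on all level-$1$ signs except that of $\mathcal C^1_z$. This last sign is negative with some probability $p\ge1/2$, and making it positive increases $\omega$. Let $a=|1-\psi_z|$, and let superscripts denote the value of an indicator for the two signs. The conditional expectation of $(1-\psi_z)1_A$ is

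$$a\big(p1_A^--(1-p)1_A^+\big),$$

and likewise for $T$. There are two cases.

- If $\lambda\|\mathcal C_z^1\|<1$, then $g_z=0$. The expression is nonnegative for decreasing $A$, and at most $a(2p-1)$ for increasing $T$.
- Otherwise it differs from the conditional expectation of $g_z1_A$, or of $g_z1_T$, by a number in $[-a(1-p),0]$.

By (2), both errors are bounded by the corresponding term of $\epsilon_z$. This proves (a) and (b).

For (c), argue at level $0$, where the positive sign is favoured. Flipping a cluster of weight less than $1/\lambda$ does not change $G^+$. Larger clusters are negative with a probability controlled as above. Hence $E_j[\psi_z;A]\ge-\epsilon_z$, and (a) gives (c).

In (d), $g_z\neq0$ forces $1\le\lambda\|\mathcal C_z^1\|\le\lambda V$, which gives the bound. Exchanging the two levels proves the mirror statements. ∎

**Proof of Lemma 3.** Write $\sum'_c$ for a sum over one period of cells, divided by the area of that period. Let $\sigma_c$ be the standard deviation of $\sum_{z\in S_c}\psi_z$. All covariances of $\psi$ are nonnegative, so (P2) gives $\sum_c'\sigma_c^2\le C/\lambda$. By Cauchy–Schwarz,

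$${\sum_c}'\sigma_c\le C(\lambda W)^{-1/2}=o(1).\tag{7}$$

Let $Y_c$ be the mass of $S_c$, and let $A_c=\{Y_c>W/\sqrt\beta\}$, a decreasing event. Marked cells for which $A_c$ fails contribute at most $\sqrt\beta$. By (P3a) and (P2),

$$E_j[Y_c;A_c]\le|S_c|P_j(A_c)+\sigma_c+\sum_{z\in S_c}\epsilon_z.$$

The first term is at most $C\sqrt\beta\,E_jY_c$. Sum over $c$ and use (3) and (7). ∎

**Proof of Lemma 4.** Suppose there is a trap, and work under $P_2$. By association, the events $T_z$ have substantial probability. The function $\sum_{c:z\in S_c}1_{T_c}-1_{T_z}$ is increasing. Therefore

$$0\le\operatorname{Cov}(\psi_z,1_{T_z})\le\sum_{c:z\in S_c}\operatorname{Cov}(\psi_z,1_{T_c}).$$

The average of the right side is at most $\sum'_c\sigma_c=o(1)$. Thus

$$\langle E[1-\psi_z\mid T_z]\rangle\ge\tfrac14-o(1).$$

On the other hand, $g_z1_{A_z}$ is decreasing, so (P3b) and association give

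$$E[1-\psi_z\mid T_z]\le E[g_z;A_z]+\frac{\epsilon_z+E[g_z;T_z\setminus A_z]}{P(T_z)} .$$

We claim that the numerator has average $o(1)$. Components which are not heavy contribute $o(1)$ by (P3d). An infinite component is invariant under a nonzero period, so its set (4), being finite, is empty.

By (3), the expected number of finite heavy components per site is at most $2/(K^2W)$. Those whose set (4) has mass at most $KW$ contribute at most $2/K$. The others contribute $o(1)$ by Lemma 3 with $\beta=C/K^2$.

We obtain $1/4\le1/10+o(1)$, a contradiction. ∎

**Proof of Lemma 5.** Extend $\gamma$ by a downward vertical ray at its start and an upward vertical ray at its end. The extended curve avoids $F$. The parity of its intersection number with a leftward horizontal ray is locally constant in the starting point of that ray, off the curve. It is therefore constant along $F$.

We may assume that $\Gamma$ is simple. Start the ray on $\Gamma$ at height $s+\frac12$. Every excursion of $\gamma$ between rows $s$ and $s+n$ stays on one side of $\Gamma$. Those on the right miss the ray. Those on the left meet it once if they are crossings, and zero or two times otherwise. ∎

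**Proof of Lemma 6.** (1) Choose $s$ for which no suitable interval exists. For every integer $x$, one of the events "$\mathrm{Feet}$ has a point $<x$" and "$\mathrm{Feet}$ has a point $>x+L'$" has probability more than $\eta'/2$. The first does for large $x$, and the second does for very negative $x$.

Hence, for some $x$, a foot $\le x$ and a foot $\ge x+L'$ each occur with probability more than $\eta'/2$. Intersect these two decreasing events with $\{\psi\le0\text{ on }B\}$. Since $B\cap\Sigma(s,n,t)$ is connected, we obtain a wall with probability at least $\kappa\eta'^2/4$.

(2) We first record a deterministic construction.

> **Pillar construction.** Let $s^-<s-50k$ and $s^+>s+50k$. Take a path which stays in rows $\le s^-+n$ and reaches a row $\le s^-$, and a path which stays in rows $\ge s^+$ and reaches a row $\ge s^++n$. Join their starting points by a vertically monotone path, possibly a single site. The union contains a pillar at $s$ whose $(s,n)$-crossing meets the joining path.

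To see this, traverse the first path backwards, then the joining path, then the second path. Let $s^-<s'<s^+$. A visit to row $s'+n$ followed by a visit to row $s'$ would have to occur within the joining path. This is impossible, because that path is monotone and starts below row $s'+n$. So any upward $(s-50k,n+100k)$-crossing in the concatenation is a pillar. Its $(s,n)$-crossing begins before the second path and ends after the first, and hence meets the joining path.

Now take $s$ midway between $s^-$ and $s^+$. With probability at least $\eta^2\kappa-\eta'$, both events occur, $\psi\le0$ on $B$, and $\mathrm{Feet}(s,n,4k)\subset I_s$. Joining inside $B$ gives a pillar with foot in $I_s$.

(3) Take $z$ from $\mathsf T(n+2k)$. Let $u_s$ and $d_s$ be the events $\mathrm{Up}(s,n+1)$ and $\mathrm{Down}(s,n+1)$ with $B$ replaced by $\{z\}$. Then $P_2(u_s\cup d_s)\ge\kappa$ for all $s$. For the largest $s$ with $P_2(u_s)\ge\kappa/2$, we also have $P_2(d_{s+1})\ge\kappa/2$.

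The event $u_s\cap d_{s+1}$ has probability at least $\kappa^2/4$. On it, $z$ is joined in $X^-\cap\Sigma(s+1,n,1)$ to an $(s+1,n)$-crossing. Choose one such crossing measurably and let $x$ be a median of its foot. The existence of such a crossing with foot $\le x$, and with foot $\ge x$, are decreasing events of probability at least $\kappa^2/8>\eta'$.

By (P1), these lower bounds persist under $P_{-1}$ for all $\mathcal B$-translates. Move $z$ to within $q$ of the left side of $B$, and to within $q$ of the right side, using the same vertical shift. Condition $\mathsf H$ then forces $L\ge2R-2q\ge R$.

Next move $z$ to within $q$ of the top and of the bottom of $B$. We have

$$\mathrm{Up}(s,n+1)\subset\mathrm{Up}(s,n),\qquad\mathrm{Down}(s,n+1)\subset\mathrm{Down}(s+1,n).\tag{8}$$

So we obtain events as in (2) with $s^+-s^-\ge2R-2q-2\ge200k_0$. ∎

**Proof of Lemma 7.** For each $z$, choose $w=w(z)\in\mathcal B$ coordinatewise and periodically, with $z-w\in[0,q)^2$. Call a row $s$ *relevant* for $z$ if

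$$s_0-t\le s-w_2\le s_0+500k+t.$$

Call $z$ *stray* if the translate by $w$ of one of the following events occurs:

- $\mathrm{Down}(s_0,n)$;
- $\mathrm{Up}(s_0+500k,n)$;
- $\{\mathrm{Feet}(s-w_2,n,t)\not\subset I_{s-w_2}\}$, for a relevant $s\in\mathcal R$.

This is a decreasing event depending only on $G^+$. For $j\ge0$ its $P_j$-probability is at most $2\eta+C\eta'\le3\eta$. The mass bound follows from (P3c).

Let $S_{(s,I)}$ consist of the $z$ for which $s$ is relevant and $I_{s-w_2}+w_1$ meets $I$. This set occupies at most $Ck$ consecutive rows, and in each row it lies in an interval of length $CL$. Each site lies in at most $C$ such sets, and there are at most $1/(k\ell)\le C/W$ cells per site. Since $k,L\le W$ and $M\ge CW$ for small $\lambda$, these sets form a cell system.

For $F$ and $z$ as in the statement, $F$ realizes the translates by $w$ of $\mathrm{Up}(s-t-w_2,n)$ and $\mathrm{Down}(s+t-w_2,n)$. As $z$ is not stray, $s$ is relevant. This gives (1). If $s\in\mathcal R$, all feet of $(s,n)$-crossings in $F$ lie in $I_{s-w_2}+w_1$, which gives (2). ∎

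**Proof of Lemma 8.** Use Lemma 7 with $t=4k$, $L'=L$ and $\mathcal R=k\mathbb Z$. By $\mathsf T(n+2k)$, (P1) and (P4), every site has an $X^-$-component of span at least $n+2k$ with $P_0$-probability at least $\kappa^2$.

We consider two choices of a decreasing event $Z_z$. Each asserts that $z$ lies in a connected set $F_0\subset G^-$ of span at most $n+4k$ with a certain lower bound on its mass.

Suppose that $Z_z$ holds, that $z$ is not stray, and that its $X^-$-component has span at least $n+2k$. Enlarge $F_0$ within $X^-$, if necessary, to a connected set of span between $n+2k$ and $n+4k$. For some $s\in\mathcal R$, this set contains an $(s,n)$-crossing and lies in $\Sigma(s,n,4k)$. Let $F$ be its component in $X^-\cap\Sigma(s,n,4k)$. By Lemma 7, $z\in S_c$ for a cell $c=(s,I)$ such that $F$ has a foot in $I$, and all its feet at $s$ lie within $L$ of $I$.

Call the cells obtained in this way *loaded*, and fix a witness $F$ for each. For given $s$, distinct witnesses are disjoint, and each serves at most $C$ cells. Let $\beta/W$ be the expected number of loaded cells per site under $P_0$. By (P1), association and Lemma 3,

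$$\kappa^2\langle E_2[g_z;Z_z]\rangle\le\kappa^2\langle E_0[g_z;Z_z]\rangle\le3\eta+C\sqrt\beta+o(1).\tag{9}$$

(1) Let $Z_z$ require that the sites of $F_0$ within $1200k$ rows of $z$ have mass at least $KW$. By Lemma 7(1), each witness has mass at least $KW$ within $1800k$ rows of row $s-s_0$. A site is counted in this way for at most $C$ cells. Hence $\beta\le C/K$, and (9) gives $\langle E_2[g_z;Z_z]\rangle\le3\eta/\kappa^2+o(1)$.

Put $A_z^0=\mathrm{Short}_z(n)\cup Z_z\cup\{z\text{ is stray}\}$. The mass bound holds for small $\eta$. In a heavy component of span at most $n$, the event $A_z^0$ holds at every site. In a component of span between $n$ and $n+4k$, all non-stray sites are within $1200k$ rows of each other, by Lemma 7(1). If $Z_z$ fails at one of them, their total mass is less than $KW$.

(2) By (1) and the bounds (3), the components of $G^-$ of span greater than $n+4k$ carry expected mass at least $1/4-1/25-o(1)$ per site under $P_2$. Apply (P3c) to the event that the $X^-$-component of $z$ has span at least $n+4k$. For some $z$ this event has probability at least $1/6\ge\kappa$.

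(3) Take $Z_z=\mathrm{Short}_z(n+1)$. Then (9) gives $\beta\ge c\kappa^4$, and every witness is heavy.

Call $s\in\mathcal R$ *active* for a site $x$ if the component of $x$ in $X^-\cap\Sigma(s,n,4k)$ contains an $(s,n)$-crossing. Call $s$ *extreme* for $x$ if it is among the $100$ smallest or the $100$ largest active values. Each site has at most $200$ extreme values. So the loaded cells $(s,I)$ for which $s$ is extreme for every site of the witness have expected number at most $C/(K^2W)$ per site.

Consequently there is a cell $(s,I)$ which, with substantial $P_0$-probability, is loaded and has a site $x$ in its witness $F$ for which $s$ is not extreme. This site has active values $s'\le s-100k$ and $s''\ge s+100k$. Apply the pillar construction at $x$, with $s^-=s'+4k$ and $s^+=s''-4k$. The $(s,n)$-crossing of the resulting pillar passes through $x$. It therefore lies in $F$, and its foot is within $L$ of $I$.

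The existence of such a pillar is a decreasing event, so it also has substantial $P_{-1}$-probability. ∎

**Proof of Proposition 1.** We construct a trap for $G^-$ or $G^+$, contradicting Lemma 4.

*Step 1: the scale $(1,k_0)$ is regular.* Here $L=W/k_0\ge100R$ for small $\lambda$. Tile the plane by rectangles of width $\lfloor L/10\rfloor$ and height $k_0$. These tiles form a cell system. Let $E^\pm$ be the event that a path in $X^\pm$, within rows $-2R,\dots,2R$, joins $B$ to $\{|x_1|\ge L/2\}$.

Suppose $P_1(E^+)>\eta'$. Then a fixed rectangle of width at least $2L/5$ and height $4R$ is crossed horizontally in $X^+$ with probability at least $\eta'/2$. Given a tile, take two $\mathcal B$-translates of this event, one just above the tile and one just below, extending at least $L/10$ beyond it on each side. Join the crossings near both ends by requiring $\psi\ge1$ on a bounded number of translates of $B$.

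This defines an increasing event $T_c$ of substantial $P_2$-probability. On it, every component of $G^-$ meeting the tile is covered by $C$ tiles. With $A_z=\emptyset$ we have a trap. Hence $P_1(E^+)\le\eta'$, and similarly $P_{-1}(E^-)\le\eta'$.

These bounds give $\mathsf H(1,4k_0,L)$. Condition $\mathsf V(1,k_0)$ holds with $s_0=-R-2$, since both events are then empty. Condition $\mathsf T(1+2k_0)$ follows from (P4).

For $\mathsf S(1)$, take $w\in\mathcal B$ with $z\in w+B$. On $\mathrm{Short}_z(1)$, either $E^-+w$ occurs, or the union of a bounded number of tiles around $z$ is heavy. The first possibility contributes at most $\eta'+o(1)$ by (P3c). The second contributes $o(1)$ by Lemma 3 with $\beta=C/K^2$.

*Step 2: the last regular scale.* Condition $\mathsf S(n)$ fails for $n\ge K^2W$, by (3) and because $g\ge1$ on $G^-$. Lemma 6(3) bounds $k$. We can therefore choose a regular scale $(n,k)$ with $n$ maximal and, subject to this, with $k$ maximal.

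We claim that some sign has pillars at $(n,k)$. For $k=k_0$ this is Lemma 6(3). Otherwise, $(n+1,k/2)$ is not regular. It inherits $\mathsf T$ from $(n,k)$. It also inherits $\mathsf H$, since $\mathrm{Feet}(s,n+1,2k)\subset\mathrm{Feet}(s,n,4k)$. So $\mathsf S(n+1)$ or $\mathsf V(n+1,k/2)$ fails for some sign.

If $\mathsf S(n+1)$ fails, use Lemma 8(3). If $\mathsf V(n+1,k/2)$ fails, take the largest $s$ for which $\mathrm{Down}(s,n+1)$ has probability at most $\eta$. Then $\mathrm{Down}(s+1,n+1)$ and $\mathrm{Up}(s+250k,n+1)$ both have probability greater than $\eta$. Now (8) and Lemma 6(2) prove the claim.

The scale $(n,2k)$ is not regular either. It satisfies $\mathsf V$ and $\mathsf S$, and it satisfies $\mathsf T$ by Lemma 8(2). Hence

$$\mathsf H(n,8k,L/2)\text{ fails for some sign.}\tag{10}$$

Fix a sign which has pillars. We distinguish whether $\mathsf H(n,20k,L/10)$ holds for that sign.

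*Step 3: the case in which it holds.* By the mirror operation, assume the sign is $-$. Then the sign in (10) is $+$. By Lemma 6(1), with substantial $P_1$-probability $X^+$ contains an $(s_*,n,8k)$-wall over a fixed interval of length $L/2$.

Apply Lemma 7 with $t=20k$, $L'=L/10$ and $\mathcal R\subset s_*+\mathcal B_2$. Put $A_z=A_z^0\cup\{z\text{ is stray}\}$. For $c=(s,I)$, let $T_c$ be a $\mathcal B$-translate of the wall event, at row $s$ and over an interval containing all points within $L/10$ of $I$.

Let $z$ belong to the set (4) of a heavy component $F$. Suppose $F$ has span at least $n+20k$. Choose a connected subset containing $z$ of span exactly $n+20k$, and a path in it from its lowest row $r$ to its highest row. Take $s\in\mathcal R\cap[r+9k,r+11k]$. The path runs from below $\Sigma(s,n,8k)$ to above it. By Lemma 7, all its feet at $s$ are within $L/10$ of an interval $I$ with $z\in S_{(s,I)}$. By (5) the path meets a wall in $X^+$, which is impossible for a path in $G^-$.

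So $F$ has span less than $n+20k$. If its span is at least $n+2k$, Lemma 7(2) puts all its non-stray sites in one cell. Otherwise Lemma 8(1) applies. We have constructed a trap.

*Step 4: the case in which it fails.* This time assume the sign is $+$. Under $P_1$ we have pillars in $X^+$ at some row $s_*$. By Lemma 6(1) we also have walls in $X^+$ with $t=20k$, over an interval of length $L/10$.

By the pigeonhole principle, with substantial probability there is a pillar whose foot at $s_*$ lies in a fixed interval $I_*$ of $\ell$ sites. Choose one measurably, and let $x(s')$ be a median of its foot at $s'$. Let $E^{\ge}(s')$ be the increasing event that some pillar has its foot at $s_*$ in $I_*$ and its foot at $s'$ at least $x(s')$. Define $E^{\le}(s')$ similarly. Both events have substantial probability.

Apply Lemma 7 for the sign $-$, with $t=4k$, $L'=L$ and $\mathcal R\subset s_*+\mathcal B_2$. Again put $A_z=A_z^0\cup\{z\text{ is stray}\}$.

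Given $c=(s,I)$, choose $w,w'\in\mathcal B$ with $w_2=w_2'=s-s_*$ and $w_1'-w_1\le4\ell$, such that $I_*+w_1$ is to the left of $I$ and $I_*+w_1'$ is to its right. Choose rows

$$s_1\in[s-22k,s-21k],\qquad s_2\in[s+21k,s+22k]$$

to which the wall event can be moved by $\mathcal B$. Put $x_i=x(s_i-w_2)$. Let $T_c$ be the intersection, over $i=1,2$, of the following events:

- $E^{\ge}(s_i-w_2)+w$;
- $E^{\le}(s_i-w_2)+w'$;
- a $\mathcal B$-translate of the wall event, at row $s_i$ and over an interval containing $[x_i+w_1,x_i+w_1']$.

By (P1), $T_c$ has substantial $P_2$-probability.

On $T_c$, let $\Gamma\subset G^-$ be an $(s,n)$-crossing with foot in $I$. Let $F$ be its component in $G^-\cap\Sigma(s,n,49k)$. For each $i$, the foot of $\Gamma$ lies between the feet of the two pillars. By Lemma 5, the same is true of every $(s',n)$-crossing in $F$, at its own row $s'$. In particular, the feet of $F$ at $s$ are within $5\ell$ of $I$, and its feet at $s_i$ lie in $[x_i+w_1,x_i+w_1']$.

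If $F$ reached row $s-49k$, it would contain a path from that row to row $s+n$. This path runs from below $\Sigma(s_1,n,20k)$ to above it, contradicting (5). The wall at $s_2$ similarly prevents $F$ from reaching row $s+n+49k$. Thus $F$ is an entire component of $G^-$.

It follows that a component of $G^-$ has feet in at most $C$ cells $c$ for which $T_c$ holds. Indeed, only a bounded number of rows of $\mathcal R$ can occur, with a bounded number of cells in each.

Finally, let $z$ belong to the set (4) of a heavy component of span at least $n+2k$. Apply Lemma 7(2) to a connected subset containing $z$ of span exactly $n+2k$. It shows that $z\in S_c$ for one of the cells just counted. Components of smaller span are handled by Lemma 8(1). We again have a trap. ∎

**Proof of Theorem 2.** Lemma 2 and Proposition 1, with the first constant $\kappa$ of Lemma 1(3), give $-\lambda\mathcal V'(\lambda)\ge1/C'$ for all small $\lambda$ and $M\ge\lambda^{-2}$. Integration shows that $\mathcal V(\lambda)\to\infty$ as $\lambda\to0$, uniformly in such $M$. For small $\lambda$ we may therefore take $\kappa=1/6$. A second application of Proposition 1 proves the theorem with $c_0=\varepsilon_0(1/6)$. ∎

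To remove the confinement we need a gluing estimate. Here $Z_{N,v}(\lambda,h)$ is defined as in Section 2.3, for any $v\in N^{-1}\mathbb Z^2$.

**Lemma 9.** *Let $N\ge r$ and let $\rho$ be an invariant gradient measure. Suppose that $v$ and the tilt of $\rho$ are both within $1/r$ of $u$. Then, for $\lambda\le1$ and all $h$,*

$$-N^{-2}\log Z_{N,v}(\lambda,h)\le\Phi_r(\rho)+(C\lambda+C'r^{-1/4})(1+\Delta_r(\rho))+C'r/N .$$

*Proof.* Put $b(x)=\lfloor v\cdot x+h\rfloor$ and $\Delta=\Delta_r(\rho)$. Place $\lfloor N/r\rfloor^2$ disjoint blocks of side $r$ in $\Lambda_N$. In each block take an independent sample $\varphi$ of $\rho$, shifted by an integer so that the block average of $\varphi-b$ lies in $[0,1)$. The block average of $E(\varphi-b)^2$ is then at most $C(1+\Delta)$.

Let $d(x)$ be the distance to the inner boundary of the block. Obtain $\tilde\varphi$ by truncating $\varphi$ to $[b-d,b+d]$, and put $\tilde\varphi=b$ outside the blocks. This defines a random element of $\Omega_{N,v}$. Its expected confinement energy is at most $C\lambda(1+\Delta)N^2$.

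The correction $Y_x=\varphi(x)-\tilde\varphi(x)$ satisfies

$$E|Y_x|\le\frac{E(\varphi(x)-b(x))^2}{1+d(x)} .$$

Both $P(Y_x\ne0)$ and $\operatorname{Ent}(Y_x)$ are at most $C\sqrt{E|Y_x|}$. The block average of $1/(1+d)$ is at most $C\log(2r)/r$. By Cauchy–Schwarz, both quantities therefore have block average at most $C(1+\Delta)r^{-1/4}$.

The gradient of a minimum or maximum of two functions lies between their gradients. So truncation increases the energy of an edge by at most $C'$, and only if an endpoint is changed. It decreases the entropy by at most $\sum_x\operatorname{Ent}(Y_x)$. Edges not inside a block have bounded energy, and form a fraction at most $C(1/r+r/N)$ of all edges.

Before truncation, the expected internal energy of a block minus its entropy is at most $r^2\Phi_r(\rho)+C'r$. This follows from (6) applied to the $2r$ outgoing edges. Also $\Phi_r\ge-C'$ by (6). The Gibbs variational inequality for the law of $\tilde\varphi$ now gives the claim. ∎

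**Proof of Theorem 1.** Put $\lambda=r^{-1/20}$ and

$$f_M(\lambda)=-M^{-2}\int_0^1\log Z_{M,v}(\lambda,h)\,dh,\qquad f=\liminf_Mf_M(\lambda),$$

with $M$ and $v=v(M)$ as in Section 2.3. Since $f_M'=\mathcal V$, Theorem 2 gives, for large $r$,

$$\liminf_Mf_M(2\lambda)\ge f+c_0\lambda\log\frac{\lambda_0}{2\lambda}.\tag{11}$$

*A comparison measure.* Choose $h$ with $-M^{-2}\log Z_{M,v}(\lambda,h)\le f_M(\lambda)$. Let $\rho_M$ be the gradient law of a uniformly translated sample of $\nu_{\lambda,h}$. Forgetting $\varphi(0)$ loses entropy $O(\log M)$ by Lemma 1(1), and averaging over translations does not decrease entropy. Together with Shearer's inequality, this gives for each fixed $m$

$$\Phi_m(\rho_M)\le\Phi_M(\rho_M)\le f_M(\lambda)+O(M^{-2}\log M).$$

By Lemma 1(1), all height differences under $\rho_M$ have variance at most $C'/\lambda$. Pass to a local limit $\rho$ along a subsequence realizing $f$. The moment bound ensures convergence of the tilts and of the entropies on finite boxes, and the energy is lower semicontinuous. Thus $\rho$ has tilt $u$, and

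$$\Phi(\rho)\le f,\qquad\Delta_m(\rho)\le C'/\lambda\quad\text{for all }m.$$

*The free energy of $\mu$.* We claim that

$$\Phi_r(\mu)\le f+C'\lambda.\tag{12}$$

For minimal $\mu$ this follows from $\Phi_r(\mu)\le\Phi(\mu)\le\Phi(\rho)$.

For $\mu=\mu_{N,v}$, let $Z^0$ be its partition function. Shearer's inequality gives $\Phi_r(\mu)\le\Phi_N(\mu)=-N^{-2}\log Z^0$. Keeping only the confinement at the origin shows that $Z_{N,v}(\lambda^2,0)\le CZ^0/\lambda$. Apply Lemma 9 to $\rho$, with block side $\lfloor\sqrt r\rfloor$ and confinement strength $\lambda^2$. Since $r^{-1/8}\le\lambda^2$ and $N\ge r$, we obtain (12).

*Conclusion.* Apply Lemma 9 to $\mu$, with block side $r$ and strength $2\lambda$, on tori of side $M\to\infty$. For large $r$ we have $C'r^{-1/4}\le\lambda$, so

$$\limsup_Mf_M(2\lambda)\le\Phi_r(\mu)+C\lambda\,(1+\Delta_r(\mu)).$$

Combining this with (11) and (12) gives

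$$C\,\Delta_r(\mu)\ge\frac{c_0}{20}\log r-C'.$$

Both $C$ and $c_0$ are absolute, which proves the theorem. ∎

**Proof of Corollary 1.** Put $\|x\|=\sqrt{\operatorname{Var}\varphi(x)}$. This function is symmetric and subadditive. By Lemma 1, $\varphi(e_i)$ is log-concave with bounded first absolute moment, so $\|e_i\|\le C'$.

By Theorem 1 there is $y$ with $|y|_\infty<r$ and $\|y\|\ge\sqrt{c_*\log r}$. Let $m=\lceil9/\delta\rceil$ and $a=\sqrt{c_*\log r}/(4m)$. For large $r$, a shortest lattice path from $0$ to $y$ contains points $y_1,\dots,y_m$ with $\|y_i\|\in[(4i-1)a,\,4ia]$.

Let $A=\{x\in\Lambda_r:\|x\|\le a\}$. The sets $A+y_i$ are disjoint and lie in a box of $9r^2$ sites. Hence $|A|\le\delta r^2$, which is the variance bound. The bound on point probabilities follows from log-concavity. ∎

## References

[AD] R. Ahlswede, D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections. *Z. Wahrsch. Verw. Gebiete* 43 (1978).

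[AGL] M. Aizenman, S. Goldstein, J. L. Lebowitz, Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems. *J. Stat. Phys.* 103 (2001).

[AGP] A. Adhikari, R. Gheissari, R. Peled, On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces. arXiv:2609.01499.

[BMM] S. Bobkov, A. Marsiglietti, J. Melbourne, Concentration functions and entropy bounds for discrete log-concave distributions. *Combin. Probab. Comput.* 31 (2022).

[BW] R. Brandenberger, C. E. Wayne, Decay of correlations in surface models. *J. Stat. Phys.* 27 (1982).

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for random-cluster and Potts models via decision trees. *Ann. of Math.* 189 (2019).

[FS] J. Fröhlich, T. Spencer, The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. *Comm. Math. Phys.* 81 (1981).

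[GMT] A. Giuliani, V. Mastropietro, F. Toninelli, Height fluctuations in interacting dimers. *Ann. Inst. H. Poincaré Probab. Statist.* 53 (2017).

[HK] F. Henning, C. Külske, Coexistence of localized Gibbs measures and delocalized gradient Gibbs measures on trees. arXiv:2002.09363.

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae. *Ann. of Math.* 163 (2006).

[KT] L. Köhler-Schindler, V. Tassion, Crossing probabilities for planar percolation. *Duke Math. J.* 172 (2023).

[La] P. Lammers, A dichotomy theory for height functions of the BKT transition. arXiv:2211.14365.

[LL1] B. Laslier, E. Lubetzky, Tilted Solid-On-Solid is liquid: scaling limit of SOS with a potential on a slope. arXiv:2409.08745.

[LL2] B. Laslier, E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.

[LO] P. Lammers, S. Ott, Delocalisation and absolute-value-FKG in the solid-on-solid model. arXiv:2101.05139.

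[Ne] C. M. Newman, Normal fluctuations and the FKG inequalities. *Comm. Math. Phys.* 74 (1980).

[OS] S. Ott, F. Schweiger, Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. arXiv:2505.16804.

[Sh] S. Sheffield, *Random Surfaces*. Astérisque 304 (2005).

[Ta] V. Tassion, Crossing probabilities for Voronoi percolation. *Ann. Probab.* 44 (2016).

[Ve] Y. Velenik, Localization and delocalization of random interfaces. *Probab. Surv.* 3 (2006).
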